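\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Dg}{\mathfrak{D}}
\newcommand{\Bad}{\mathfrak{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{Escaping the three-dimensional Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

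\begin{abstract}
We study the mirror model on Cardy's three-dimensional Manhattan lattice, also known as the K-lattice, in which every vertex carries a mirror independently with probability $p$. We prove that infinite trajectories exist for all small $p>0$, and that a given edge lies on one with probability tending to $1$ as $p\to0$. We also show that a ray crosses a slab of thickness $L$ with probability at least of order $1/L$. This establishes the conjectured extended phase of the model, and of the associated quantum network. The proofs rest on an exploration of trajectories whose endpoints follow the harmonic measure of a Markov chain, combined with a renormalisation argument.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection*{Network models}

In a network model, a quantum particle moves along the directed edges of a graph. It is scattered at the vertices and picks up a random unitary matrix on each edge. In symmetry class C these matrices are uniform in $SU(2)$. Gruzberg, Ludwig and Read \cite{GLR99} found that, on one planar lattice, the mean conductance of such a network counts classical paths. Beamond, Cardy and Chalker \cite{BCC02} extended this to all graphs with two incoming and two outgoing edges at each vertex; see also \cite{Car05}. The classical paths are obtained by matching incoming to outgoing edges, independently at each vertex, and concatenating the matchings.

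Cardy \cite{Car10} introduced a three-dimensional analogue of the Manhattan lattice in order to study the Anderson transition through this correspondence. He showed that all paths are finite when the probability $p$ of turning is close to $1$, and left open the existence of an extended phase. Simulations show such a phase clearly \cite{NCSOS13}. The recent numerical study of Gu, Schaeffer and Hao \cite{GSH26} records that a proof is still missing, and discusses estimates that might lead to one. We give a proof for small $p$.

The closest rigorous results concern other deterministic walks in random environments. Elboim and Sly \cite{ES22} proved that the interchange process has infinite cycles in dimensions $d\geq5$. Elboim, Gloria and Hern\'andez \cite{EGH25} showed that trajectories of the unoriented Lorentz mirror model in $d\geq4$ are diffusive up to a time that is superpolynomial in $1/p$, but finite. Both arguments need random walks to avoid each other, which fails in three dimensions. On the quantum side, delocalisation in $d\geq3$ is known for the $H^{2|2}$ model \cite{DSZ10}, and recent preprints treat weakly disordered Anderson models \cite{OAI26,Sab26}. These results concern different models, and we do not use them.

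\subsection*{The K-lattice}

The vertices are the points of $\Z^3$ whose three coordinates are not all of the same parity. A \emph{line} is an axis-parallel line of $\Z^3$ whose two constant coordinates have opposite parities. Every vertex lies on exactly two lines, and the \emph{edges} are the unit segments of the lines. As in \cite{NCSOS13,GSH26}, the lines through $x$ parallel to $\be_1,\be_2,\be_3$ are directed along
\[
 (-1)^{x_2}\be_1,\qquad (-1)^{x_3}\be_2,\qquad (-1)^{x_1}\be_3,
\]
respectively. A line of direction $\pm\be_i$ is crossed alternately by lines of the two directions $\mp\be_j$, $j\neq i$. The directed lattice is invariant under translations by $2\Z^3$.

\subsection*{Random mirrors}

Fix $p\in(0,1)$ and place a mirror at each vertex independently with probability $p$. Denote the configuration by $\omega$. The \emph{successor} of an edge entering $v$ is the edge leaving $v$ on the same line if $v$ has no mirror, and on the other line if it has one. In the second case we speak of a \emph{turn}. The successor map is a bijection, and its orbits are the \emph{trajectories}. Each trajectory is a closed loop or is doubly infinite. A \emph{string} is a finite sequence of distinct edges, each the successor of the one before.

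\subsection*{Structure of the paper}

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:expl} sets up the exploration process, and Section~\ref{sec:cells} applies it on the scale of the mean free path $1/p$. We prove the existence of infinite trajectories in Section~\ref{sec:inf} and the conductance bounds in Section~\ref{sec:cond}.

\subsection*{Notation}

Distances and diameters refer to the supremum norm. Two points of $\Z^3$ are \emph{neighbours}, written $x\sim y$, if they differ by a unit vector. A set is \emph{$*$-connected} if it is connected by steps of length one in the supremum norm. From Section~\ref{sec:cells} on we fix a parameter $\eta$ and let $p\to0$. Constants $C$ and error terms $o(1)$ may depend on $\eta$, but they are uniform in the domain and in all other choices.

\subsection*{Main mathematical tools}

Our exploration resembles the method of Burghart and Th\'evenin \cite{BT23} for concatenations of uniform random matchings. They follow a string until it first meets a prescribed set, and observe that it meets this set at a uniform point. Running such explorations one after another expresses the probability that several strings close up into loops as a product.

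On a lattice the endpoint is no longer uniform. However, once we condition on the set of edges that the strings cover, its law is again explicit: it is the harmonic measure of a Markov chain on that set (Lemma~\ref{lem:exit}). This identity is a weighted relative of the BEST theorem on Euler tours; see \cite{LJ14,HH24} for probabilistic uses of that theorem. It survives successive explorations, so we again obtain a product (Lemma~\ref{lem:product}).

The factors of this product are controlled by a Dirichlet form. Combining an exact identity with resistance estimates in this way is in the spirit of \cite{DSZ10}. The union bound over embedded binary trees in Section~\ref{sec:inf} is modelled on R\'ath's argument for random interlacements \cite{Rat15}. The short-time coupling with a memoryless flight in Lemma~\ref{lem:typical} is standard, compare \cite{LT20,EGH25}.

\section{Main Results}\label{sec:results}

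Let $\theta(p)$ be the minimum, over all edges $e$, of the probability that the trajectory of $e$ is infinite. Our first result shows that dilute mirrors trap only a small fraction of the rays.

\begin{theorem}\label{thm:inf}
We have $\theta(p)\to1$ as $p\to0$. In particular, for all sufficiently small $p>0$ there are almost surely infinite trajectories.
\end{theorem}

Next we consider transport through the slab $\{0\leq x_1<L\}$. Let $\tau_p(L)$ be the probability that the trajectory started from the edge from $(-1,0,1)$ to $(0,0,1)$ reaches $\{x_1=L\}$ before it returns to $\{x_1=-1\}$. Ohm's law predicts that $\tau_p(L)$ is of order $1/L$, and we prove the lower bound.

\begin{theorem}\label{thm:slab}
For every sufficiently small $p>0$ there is $\kappa=\kappa(p)>0$ such that $\tau_p(L)\geq\kappa/L$ for all $L\geq1$.
\end{theorem}

In the class C network on the K-lattice, each edge carries a copy of $\mathbb C^2$ and an independent Haar-distributed element of $SU(2)$. Each vertex scatters by the matrix
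\[
 \begin{pmatrix}\sqrt{1-p}&\sqrt p\\-\sqrt p&\sqrt{1-p}\end{pmatrix}\otimes \mathrm{Id}_2,
\]
whose diagonal entries correspond to going straight. Restrict the network to a finite set of vertices, and possibly cut some further edges. Given a set of open incoming edges and a set of open outgoing edges, let $\mathbf t$ be the corresponding block of the scattering matrix. The \emph{conductance} between the two sets is $\operatorname{Tr}\mathbf t^\dagger\mathbf t$. By \cite[Theorem~2]{Car10}, which goes back to \cite{BCC02},
\begin{equation}\label{eq:qc}
 \bE[\operatorname{Tr}\mathbf t^\dagger\mathbf t]=2\,\bE\big[\#\{\text{strings from the first set to the second}\}\big].
\end{equation}

\begin{corollary}\label{cor:quantum}
Let $p>0$ be sufficiently small.
\begin{enumerate}[(i)]
\item Cut an edge inside a finite box. The mean conductance from this edge to the boundary is at least $2\theta(p)>0$, whatever the size of the box.
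\item The mean conductance from the left to the right face of $[0,L)\times[0,\lambda)^2$, divided by $\lambda^2$, converges as $\lambda\to\infty$ to a limit that is at least $\kappa/(2L)$.
\end{enumerate}
\end{corollary}

\begin{remark}
At $p=1$ all trajectories are hexagons. For general $p$, a trajectory can pass from one of these hexagons to another only at a vertex without a mirror. Counting self-avoiding paths of hexagons shows that all trajectories are finite when $5(1-p)<1$. Together with Theorem~\ref{thm:inf}, this shows that the model has a phase transition.
\end{remark}

\begin{remark}
We do not compute the range of admissible $p$, and we do not prove an upper bound on $\tau_p(L)$. Identity \eqref{eq:qc} concerns the conductance at zero energy, and Corollary~\ref{cor:quantum} makes no claim about other energies.
\end{remark}

\begin{remark}[Outline of the proofs]
We send light into a large domain from all of its boundary, and show that few edges stay dark. If a region contains many dark edges, we go to its border. There we find many closed loops that run for a long time among lit edges. Lemma~\ref{lem:product} shows that this is very unlikely, provided the lit edges conduct well from the border to the boundary of the domain. A deterministic argument, Lemma~\ref{lem:tree}, shows that one can always select border points with this property. That lemma is the step which would fail in two dimensions.
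\end{remark}

\section{Diagrams and the exploration process}\label{sec:expl}

Throughout, $p\leq1/2$. Let $\Lambda$ be a finite set of vertices. The edges of $\Lambda$ are those with at least one endpoint in $\Lambda$. Such an edge is an \emph{entrance} if its tail is outside $\Lambda$, and an \emph{exit} if its head is outside $\Lambda$. There are as many entrances as exits.

Since the successor map is injective, the trajectory from an entrance reaches an exit. The string from an entrance to the first exit after it is called a \emph{lit string}, and its edges are \emph{lit}. The other edges of $\Lambda$ are \emph{dark}. They form closed loops inside $\Lambda$.

\begin{definition}
A \emph{diagram} is a triple $\Dg=(G,S,T)$ of finite sets of edges. A configuration \emph{realises} $\Dg$ if $G$ is a disjoint union of strings whose first edges form $S$ and whose last edges form $T$. We only consider diagrams that can be realised. A realised diagram is \emph{complete} if its strings are all the lit strings, possibly together with some strings of dark edges.
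\end{definition}

At each vertex $v$, the number of edges of $G\setminus T$ entering $v$ equals the number of edges of $G\setminus S$ leaving $v$. We call $v$ \emph{free} if this number is two, and \emph{forced} if it is one. The diagram determines whether a forced vertex has a mirror.

The \emph{walk} of $\Dg$ is the following Markov chain on $G$, stopped on $T$. At a forced vertex it takes the only outgoing edge in $G\setminus S$. At a free vertex it turns with probability $p$ and otherwise goes straight, independently at each visit.

\begin{lemma}\label{lem:exit}
The walk of $\Dg$ stops almost surely. For $s\in S$ and $t\in T$,
\[
 \bP[\text{the string from $s$ ends at $t$}\mid\omega\text{ realises }\Dg]=\bP[\text{the walk from $s$ stops at $t$}].
\]
\end{lemma}

\begin{proof}
Condition on the forced vertices being in the required states. The successor map is then a bijection from $G\setminus T$ to $G\setminus S$. It splits $G$ into strings from $S$ to $T$ and closed loops, and $\omega$ realises $\Dg$ exactly when there is no loop. Let $\Pi$ be the matrix of this map, indexed by $G$, with zero rows on $T$. Its expectation $\bar\Pi$ is the transition matrix of the walk.

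Let $E_{ts}$ be the matrix whose only nonzero entry is a $1$ at $(t,s)$. Then $\Pi+zE_{ts}$ is the weighted adjacency matrix of a disjoint union of paths and cycles. Each cycle contributes one minus its weight to the determinant, so
\[
 \det(I-\Pi-zE_{ts})=\mathbf 1\{\text{no loop}\}\big(1-z\,\mathbf 1\{\text{the string from $s$ ends at $t$}\}\big).
\]
Changing the state of one free vertex changes $\Pi$ by a fixed matrix of rank one. The left-hand side is therefore affine in each of these independent states, and its expectation is $\det(I-\bar\Pi-zE_{ts})$.

Taking $z=0$ gives $\det(I-\bar\Pi)=\bP[\text{no loop}]>0$, so the walk stops almost surely. Finally,
\[
 \det(I-\bar\Pi-zE_{ts})=\det(I-\bar\Pi)\big(1-z\,(I-\bar\Pi)^{-1}_{st}\big),
\]
and $(I-\bar\Pi)^{-1}_{st}$ is the probability that the walk from $s$ stops at $t$. Comparing the coefficients of $z$ proves the claim.
\end{proof}

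A function $u$ on $G$ is \emph{harmonic} if $u=\bar\Pi u$ on $G\setminus T$. At a free vertex $v$, let $\Delta_v$ be the absolute difference of the values of $u$ on the two outgoing edges. Set $\Delta_v=0$ at all other vertices. For a set $U$ of vertices write $D(U)=\sum_{v\in U}\Delta_v^2$, and let $D$ be the sum over all vertices.

\begin{lemma}\label{lem:energy}
Let $u$ be harmonic. Its values on an edge entering a free vertex $v$ and on the straight continuation of that edge differ by $p\Delta_v$. Moreover,
\begin{equation}\label{eq:energy}
 2p(1-p)D=\sum_{t\in T}u(t)^2-\sum_{s\in S}u(s)^2.
\end{equation}
\end{lemma}

\begin{proof}
If $u$ takes the values $y,z$ on the edges leaving a free vertex $v$, it takes the values $(1-p)y+pz$ and $py+(1-p)z$ on the corresponding entering edges. This gives the first claim. It also shows that the outgoing sum of squares exceeds the incoming one by $2p(1-p)\Delta_v^2$. At a forced vertex the incoming and outgoing values agree. Summing over all vertices gives \eqref{eq:energy}.
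\end{proof}

We now run several explorations in succession. Let $A$ be a finite set of edges, and for each $a\in A$ fix a set $Z_a$ of edges with $a\notin Z_a$. Let $\gamma_a$ be the string from $a$ to the first edge of $Z_a$ on its trajectory, if there is one, and call that edge $s_a$. Let $F_0$ be the event that all $a\in A$ are dark and that the strings $\gamma_a$ exist and are pairwise disjoint.

On $F_0$, and for $I\subseteq A$, let $\Dg_I$ be the complete diagram whose dark strings run from the edges $s_a$, $a\in I$, to the next edge in $A$. Let $u_I(e)$ be the probability that the walk of $\Dg_I$ from $e$ stops in $A$.

\begin{lemma}\label{lem:product}
Let $F\subseteq F_0$ be an event on which $\min_{a\in I}u_I(s_a)\leq\delta$ for every nonempty $I\subseteq A$. Then $\bP[F]\leq\delta^{|A|}$.
\end{lemma}

\begin{proof}
First reveal the strings $\gamma_a$. Abort unless they exist, are disjoint and have all their vertices in $\Lambda$. Let $S$ consist of the entrances and the edges $s_a$, and let $T$ consist of the exits and $A$. Follow the trajectory from each edge of $S$ until it first meets $T$. It does meet $T$, since a trajectory from $s_a$ that never exits returns to $a$. These strings are disjoint, because $s_a$ can be reached only through $a$, and an entrance only through an exit. As $|S|=|T|$, they realise a diagram $(G,S,T)$. Reveal the set $G$, but not the individual strings.

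Now perform $|A|$ rounds. In each round, choose among the remaining edges $s_a$ one from which the walk of the current diagram is least likely to stop in $A$. Abort if this probability exceeds $\delta$. Otherwise reveal the string from $s_a$, abort if it does not end in $A$, and remove it from the diagram.

Before each round, the information revealed so far is the intersection of two events. One prescribes the states of the vertices passed by the revealed strings. The other says that $\omega$ realises the current diagram. No vertex passed by a revealed string is free in the current diagram, since one of its incoming edges is not in the current set $G\setminus T$. Hence the states of the free vertices have the same conditional law as in Lemma~\ref{lem:exit}. Each round is therefore survived with conditional probability at most $\delta$.

On $F$ the current diagram is always one of the $\Dg_I$, and the procedure never aborts.
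\end{proof}

\section{Cells and blocks}\label{sec:cells}

Fix $\eta\in(0,1/8]$, and set $\eps=\eta/16$ and $\alpha=2\log(1/\eps)$. A constant $\beta\geq10\alpha$, depending only on $\eta$, will be chosen before Definition~\ref{def:typical}. We use the integers
\[
 m=2\lceil p^{-3/4}\rceil,\quad h=\lceil\alpha/p\rceil,\quad R=\lceil\beta/(pm)\rceil,\quad M=Rm,\quad J=\lceil\log(1/p)\rceil,\quad k=J^2.
\]
Thus $pm\to0$ and $pm^2\to\infty$, while $h$ and $M$ are of order $1/p$. We always assume that $p$ is small enough.

\subsection*{Good cells}

A \emph{cell} is a cube $mz+[0,m)^3$ with $z\in\Z^3$. From now on $\Lambda$ is a finite union of cells. A \emph{piece} of a cell consists of the $m$ vertices of a line inside the cell, together with the $m+1$ edges of that line incident to them. A \emph{sheet} is the set of pieces of a cell that lie in one plane $\{x_i=\text{const}\}$.

A cell has $3m$ sheets. Each sheet consists of $m/2$ pieces in each of two directions, and any two perpendicular pieces of a sheet cross. Each piece belongs to two sheets, and every piece crossing it belongs to one of these two.

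A piece of a cell in $\Lambda$ is \emph{lit} if all its edges are lit. A cell in $\Lambda$ is \emph{bad} if one of its sheets contains more than $\eta m$ pieces that are not lit. All other cells, including those outside $\Lambda$, are \emph{good}.

Given a complete diagram, call a piece of a cell in $\Lambda$ \emph{full} if all its edges lie in $G$ and none of them is the first or last edge of a dark string. Lit pieces are full.

\begin{lemma}\label{lem:cell}
Let $u$ be harmonic for a complete diagram. To each good cell $c\subseteq\Lambda$ one can assign a number $\nu_c$ with the following properties.
\begin{enumerate}[(i)]
\item With $\dev(\ell)=\max_{e\in\ell}|u(e)-\nu_c|$, the full pieces $\ell$ of $c$ satisfy $\sum_\ell\dev(\ell)^2\leq CD(c)/m$.
\item If $c'\subseteq\Lambda$ is a good cell sharing a face with $c$, then $(\nu_c-\nu_{c'})^2\leq Cm^{-3}D(c\cup c')$. The same holds if $c'$ lies outside $\Lambda$ and $\nu_{c'}$ is a number such that $u=\nu_{c'}$ on all exits from $c$ into $c'$.
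\end{enumerate}
\end{lemma}

\begin{proof}
Each vertex of a full piece $\ell$ is either free or forces the walk to go straight along $\ell$. By Lemma~\ref{lem:energy}, the oscillation of $u$ on $\ell$ satisfies $\osc(\ell)^2\leq p^2mD(\ell)\leq D(\ell)/m$. Hence $\sum_\ell\osc(\ell)^2\leq2D(c)/m$.

Let $u_\ell$ be the value of $u$ on the first edge of $\ell$. If two full pieces $\ell,\ell'$ cross at $v$, then $v$ is free, and
\[
 (u_\ell-u_{\ell'})^2\leq3\big(\Delta_v^2+\osc(\ell)^2+\osc(\ell')^2\big).
\]
Summing over all such crossings gives $\sum(u_\ell-u_{\ell'})^2\leq9D(c)$.

The full pieces of a sheet $\sigma$ and their crossings form a complete bipartite graph with at least $m/4$ vertices on each side. Its Laplacian has spectral gap at least $m/4$. If $\nu_\sigma$ is the mean of $u_\ell$ over these pieces, we obtain
\begin{equation}\label{eq:sheet}
 \sum_\sigma\ \sum_{\ell\in\sigma\text{ full}}(u_\ell-\nu_\sigma)^2\leq CD(c)/m.
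\end{equation}

Next consider the graph on the sheets in which two sheets are adjacent if they share a piece. Sort the sheets into six classes by their normal direction and the parity of their constant coordinate. The graph is then a hexagon in which each vertex has been replaced by $m/2$ copies, so its spectral gap is $m/2$. Deleting the edges that correspond to pieces which are not full removes a subgraph of maximal degree at most $\eta m$. The remaining graph has gap at least $m/2-2\eta m\geq m/4$.

By \eqref{eq:sheet}, the Dirichlet form of $\sigma\mapsto\nu_\sigma$ on the remaining graph is at most $CD(c)/m$. So the mean $\nu_c$ of the $\nu_\sigma$ satisfies $\sum_\sigma(\nu_\sigma-\nu_c)^2\leq CD(c)/m^2$. Together with \eqref{eq:sheet} and the bound on the oscillations, this proves (i).

For (ii), note that $m^2/2$ lines cross the common face, and that in each of the two cells at most $\eta m^2$ of their pieces are not lit. So at least $m^2/4$ lines have lit pieces $\ell,\ell'$ in both cells. These two pieces share an edge, whence $|\nu_c-\nu_{c'}|\leq\dev(\ell)+\dev(\ell')$. Now square, average over the lines and apply (i). If $c'$ lies outside $\Lambda$, use instead the $m^2/4$ lines directed from $c$ into $c'$, at least $m^2/8$ of which have a lit piece in $c$.
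\end{proof}

\subsection*{Typical blocks}

The \emph{block} $x\in\Z^3$ is the cube $Mx+[0,M)^3$. Let $B(x)$ and $U(x)$ be the unions of the blocks $y$ at distance at most $1$ and at most $4$ from $x$, respectively. The block $x$ is \emph{bad} if $B(x)$ contains a bad cell, and \emph{good} otherwise. The set $\Bad\subseteq\Z^3$ of bad blocks is finite.

Let $Q$ be a cube of side $3M$ made of cells. An edge is \emph{deep} in $Q$ if its head is at distance more than $2h$ from the complement of $Q$. A piece \emph{succeeds} for $Q$ if the trajectory from its first edge reaches an edge deep in $Q$ within $M$ steps and with at most $J$ turns.

We now choose $\beta$. Let $(Y_t)$ be the continuous process that starts at $0$ and moves with a velocity in $\{\pm\be_1,\pm\be_2,\pm\be_3\}$, which jumps from $\pm\be_i$ to each of the two $\mp\be_j$, $j\neq i$, at rate $1/2$. The velocity is an irreducible reversible Markov chain. Its stationary law is uniform, so it has mean zero and spans $\mathbb R^3$. Hence $Y_t/\sqrt t$ converges to a nondegenerate centred Gaussian vector.

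For signs $\epsilon_1,\epsilon_2,\epsilon_3$, consider the shifted octant $\{y:\epsilon_iy_i>4\alpha\text{ for all }i\}$. From every position and velocity, the process eventually visits it with probability at least the Gaussian mass of the unshifted octant. By L\'evy's zero--one law it visits it almost surely. Choose $\beta\geq10\alpha$ so that, for all signs and initial velocities, this happens before time $\beta/2$ with probability more than $1-\eps$.

\begin{definition}\label{def:typical}
The block $x$ is \emph{typical} if the following hold.
\begin{enumerate}[(T1)]
\item Every sheet of every cell in $U(x)$ contains at most $2pm^2$ mirrors.
\item Every directed path in $U(x)$ that has at most $h$ steps, repeats no edge and turns only at mirrors, turns at most $2J$ times. (It may go straight through mirrors.)
\item Let $c$ be a cell in a block at distance at most $2$ from $x$. Let $Q$ be a cube of side $3M$ made of cells, such that $c$ lies outside $Q$ and shares a face with one of its cells. Then in every sheet of $c$, at most $\eta m/4$ pieces fail to succeed for $Q$.
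\end{enumerate}
\end{definition}

Typicality depends only on the mirrors in $U(x)$, and not on $\Lambda$.

\begin{lemma}\label{lem:typical}
A block is typical with probability $1-o(1)$.
\end{lemma}

\begin{proof}
The number of sheets and cubes involved is polynomial in $1/p$. A given sheet violates (T1) with probability at most $\exp(-pm^2/3)$, by Chernoff's bound.

A path violating (T2) turns at more than $J$ distinct vertices. Stop it at the $J$-th one. It is then determined by its first edge, by the times of its turns at new turning vertices, and by whether it turns again when it revisits each of them. The probability that such a path exists is at most $CM^3\binom hJ2^Jp^J\leq CM^3(2ph)^J/J!=o(1)$.

For (T3), fix $c$, $Q$ and a sheet. Call \emph{flight} the Markov chain on edges that turns with probability $p$ at each step. With space and time rescaled by $p$, it converges in law to $Y$. Start it from the first edge of a piece of $c$, whose head is within distance $m$ of $Q$. Choose each sign $\epsilon_i$ to point towards the centre of $Q$.

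With probability at least $1-\eps-o(1)$, the flight makes at most $J$ turns in its first $M$ steps, and at one of these steps its displacement $y$ satisfies $\epsilon_iy_i>3h$ for all $i$. At that step it is deep in $Q$, because $m\leq h$ and $M>4h$.

Now choose $k$ pieces of the sheet independently and uniformly. Reveal the trajectories from their first edges one after another, each for $M$ steps or until its $(J+1)$-th turn. Call a line \emph{used} once a revealed trajectory has run along it. There are never more than $k(J+2)$ used lines.

Couple the current trajectory with a flight that follows $\omega$ at unrevealed vertices and tosses a fresh coin at revealed ones. Both lines through a revealed mirror are used. Hence the two agree unless the flight starts on a used line or turns onto one. A straight stretch crosses any given line at most once, so this has conditional probability at most
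\[
 k(J+2)/m+p\,(J+1)\,k(J+2)=o(1).
\]
Each piece thus fails with conditional probability at most $2\eps$, and all $k$ fail with probability at most $(2\eps)^k$. On the other hand, if more than $\eta m/4$ pieces of the sheet fail, then all $k$ chosen pieces fail with probability at least $(\eta/4)^k$. The sheet therefore violates (T3) with probability at most $(8\eps/\eta)^k=2^{-k}$, which is smaller than any power of $p$.
\end{proof}

\subsection*{Exposed sets}

For a finite set $\Bad\subseteq\Z^3$ and a finitely supported function $f$ on $\Z^3\setminus\Bad$, put
\[
 \En(f)=\sum_{x\sim y,\ x,y\notin\Bad}(f(x)-f(y))^2,
\]
where the sum is over unordered pairs. Let $C_0$ be an absolute constant, to be fixed in Lemma~\ref{lem:tree}.

\begin{definition}
A set $W\subseteq\Z^3\setminus\Bad$ is \emph{exposed} if each of its points has a neighbour in $\Bad$, and $\sum_{x\in W}f(x)^2\leq C_0\En(f)$ for all finitely supported $f$.
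\end{definition}

Subsets of exposed sets are exposed. The next lemma, in which $\Bad$ is the set of bad blocks, is the main probabilistic estimate.

\begin{lemma}\label{lem:exposed}
There is $\rho=o(1)$ such that $\bP[W\text{ is exposed}]\leq\rho^{|W|}$ for every $\Lambda$ and every finite $W\subseteq\Z^3$ whose points are at mutual distance at least $10$.
\end{lemma}

\begin{proof}
Let $F_W$ be the event that $W$ is exposed and all its blocks are typical. We will show that
\begin{equation}\label{eq:FW}
 \bP[F_W]\leq(2p^{-2}4^{-k})^{|W|}.
\end{equation}
This suffices. Indeed, the sets $U(x)$, $x\in W$, are disjoint, so the blocks of $W$ are typical independently. Let $\rho_0=o(1)$ be the larger of $2p^{-2}4^{-k}$ and the probability that a block is not typical. Either the typical or the atypical blocks make up at least half of $W$. Summing over the possible sets of typical blocks gives $\bP[W\text{ is exposed}]\leq2^{|W|}\rho_0^{|W|/2}$.

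\emph{Step 1: choosing the marked edges.} Suppose that $F_W$ occurs, and let $x\in W$. Slide the cube $B(x)$ towards a bad neighbour of $x$, one cell at a time, and stop just before it first contains a bad cell. This gives a cube $Q_x$ such that the box $B(x)\cup Q_x$ consists of good cells. It also gives a bad cell $c_x$ in the next layer, and a sheet $\sigma_x$ of $c_x$ with more than $\eta m$ pieces that are not lit. There are at most $CR^3m\leq p^{-2}$ possibilities for $(Q_x,c_x,\sigma_x)$.

By (T1), at most $4pm^2\leq\eta m/4$ pieces of $\sigma_x$ contain a mirror. A piece without mirrors lies on a single trajectory, so it is entirely dark if it is not lit. By (T3), at least $\eta m/2$ pieces of $\sigma_x$ are therefore entirely dark and succeed for $Q_x$.

For the first edge $a$ of such a piece, let $Z_a$ be the set of edges deep in $Q_x$. The string $\gamma_a$ lies in $U(x)$ and runs along at most $J+1$ lines. Hence it contains the first edges of at most $J+1$ pieces of $\sigma_x$. Two such strings meet only if one contains the first edge of the other. Since $k^2J=o(m)$, at least $\frac12(\eta m/2)^k$ ordered $k$-tuples of these pieces give disjoint strings.

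A \emph{choice} consists, for each $x\in W$, of a possible triple $(Q_x,c_x,\sigma_x)$ and an ordered $k$-tuple of pieces of $\sigma_x$. There are at most $(p^{-2}m^k)^{|W|}$ choices. Given a choice, let $A$ be the set of first edges of the chosen pieces. Let $F$ be the event that
\begin{itemize}
\item $F_W$ occurs and all cells in the boxes $B(x)\cup Q_x$ are good;
\item the chosen pieces are distinct, are dark and succeed;
\item the strings $\gamma_a$, $a\in A$, are disjoint.
\end{itemize}
On $F_W$, the event $F$ occurs for at least $(\frac12(\eta m/2)^k)^{|W|}$ choices. We claim that Lemma~\ref{lem:product} applies to each $F$ with $\delta=2\eps$. Then $\bP[F]\leq(2\eps)^{k|W|}$, and summing over the choices gives \eqref{eq:FW}, because $4\eps/\eta=1/4$.

\emph{Step 2: the harmonic function on the scale of blocks.} Assume that $F$ occurs, fix a nonempty $I\subseteq A$, and write $u=u_I$. This function is harmonic for $\Dg_I$. It vanishes on the exits and equals $1$ on the $|I|$ other edges of $T$. By \eqref{eq:energy},
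\begin{equation}\label{eq:pD}
 pD\leq|I|.
\end{equation}

Take $\nu_c$ from Lemma~\ref{lem:cell}, with $\nu_c=0$ for cells outside $\Lambda$. For a good block $x$, let $f(x)=\nu_c$, where $c$ is the cell containing the point $Mx$. We apply Lemma~\ref{lem:cell}(ii) along paths of at most $CR$ good cells and use $Rm^{-3}\leq Cp^2$. This gives $\En(f)\leq Cp^2D$, and also
\begin{equation}\label{eq:nuc}
 |\nu_c-f(x)|\leq Cp\,D(U(x))^{1/2}\qquad\text{for $x\in W$ and every cell $c\subseteq Q_x$.}
\end{equation}
Since $W$ is exposed, \eqref{eq:pD} now yields
\begin{equation}\label{eq:hardy}
 \sum_{x\in W}f(x)^2\leq Cp|I|.
\end{equation}

\emph{Step 3: the walk from a deep edge.} Let $a\in I$ belong to the block $x\in W$. Define the \emph{route} from $s_a$ as the path in $G$ that goes straight at free vertices and obeys forced ones. Stop it after $h$ steps, or earlier if it reaches $T$.

The route stays in $Q_x$, while the edges of $A$ have their heads outside $Q_x$. So it can stop early only at an exit. It repeats no edge, because its rule is an injection from $G\setminus T$ to $G\setminus S$ and $s_a\in S$. It turns only at forced vertices, and hence only at mirrors. By (T2) it consists of at most $2J+1$ straight stretches. It therefore splits into at most $h/m+4J+2\leq2h/m$ parts, each running along a single piece.

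At each passage through a vertex, call the piece perpendicular to the incoming edge the \emph{crossing piece}. A given piece is the crossing piece of at most $2J+1$ passages. If the crossing piece is lit, the vertex is free. All cells of $Q_x$ are good, so at most $(2h/m)\cdot2\eta m\leq h/2$ passages have a crossing piece that is not lit.

Thus either the route ends at an exit, where $u=0$, or the walk from $s_a$ follows all of it with probability at most $(1-p)^{h/2}\leq\eps$. At each passage through a free vertex, the walk leaves the route with probability at most $p$, along the outgoing edge $e'$ of the crossing piece. Hence
\begin{equation}\label{eq:route}
 u(s_a)\leq\eps+p\sum_{\text{free passages}}u(e').
\end{equation}

Since $e'\in G$, its piece is full unless it contains a mirror, or the first or last edge of a dark string. By (T1), the first exception occurs for at most $(2h/m)\cdot8pm^2$ passages. The second concerns at most $4k$ pieces, and so at most $4k(2J+1)$ passages. As $u\leq1$, these passages contribute $O(pm+pkJ)=o(1)$ to \eqref{eq:route}.

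For a full crossing piece $\ell$ in a cell $c$ we have $u(e')\leq|\nu_c|+\dev(\ell)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:cell}(i), the terms $\dev(\ell)$ contribute at most
\[
 p\Big(h\,(2J+1)\,\frac{CD(U(x))}m\Big)^{1/2}.
\]
Using \eqref{eq:nuc}, $ph\leq C$ and $p\leq J/m$, we arrive at
\[
 u(s_a)\leq\eps+o(1)+C|f(x)|+C\Big(\frac{pJD(U(x))}{m}\Big)^{1/2}.
\]

Finally, average this over $a\in I$. Each block $x$ occurs at most $k$ times, and the sets $U(x)$ are disjoint. The Cauchy--Schwarz inequality, \eqref{eq:pD} and \eqref{eq:hardy} give
\[
 \frac1{|I|}\sum_{a\in I}u(s_a)\leq\eps+o(1)+C(kp)^{1/2}+C(kJ/m)^{1/2}\leq2\eps.
\]
This proves the claim made in Step 1.
\end{proof}

\section{Infinite trajectories -- proofs}\label{sec:inf}

\subsection*{Finding an exposed set}

We first show that a bad set near the origin always produces an exposed set, taken from a small deterministic family.

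\begin{lemma}\label{lem:tree}
There are absolute constants $b,C_0$ and families $\cW_n$, $n\geq0$, with $|\cW_n|\leq C_0^{2^n}$, whose members consist of $2^n$ points of $\Z^3$ at mutual distance at least $18$, such that the following holds. Every finite $\Bad\subseteq\Z^3$ has a \emph{rank} $n\geq-1$ with these properties.
\begin{enumerate}[(i)]
\item If $n\geq0$, some $W\in\cW_n$ is exposed.
\item If $0\in\Bad$, then $n\geq0$. If the $*$-connected component of $0$ in $\Bad$ has diameter at least $41b^j$ for an integer $j\geq0$, then $n>j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b\geq100$ be an integer. In this proof, $C$ denotes constants that do not depend on $b$, and $C_b$ constants that may. For $X\in\Z^3$ put
\[
 K(X)=bX+[0,b)^3,\qquad N(X)=bX+[-b,2b)^3.
\]
Define $\Bad_0=\Bad$, and let $\Bad_{r+1}$ be the set of $X$ for which $\Bad_r\cap N(X)$ has diameter at least $20$. Then $\diam\Bad_{r+1}\leq\diam\Bad_r/b+4$, so $\Bad_r$ is empty for large $r$. The rank is the largest $r$ with $\Bad_r\cap N(0)\neq\emptyset$, or $-1$ if there is none.

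The first claim in (ii) is clear. For the second, let $\mathcal C_r$ be the image of the component under $x\mapsto\lfloor x/b^r\rfloor$. For $r\leq j$ this set is $*$-connected and has diameter at least $40$. So each of its points is at distance exactly $20$ from another one. Hence $\mathcal C_r\subseteq\Bad_r$ implies $\mathcal C_{r+1}\subseteq\Bad_{r+1}$, and by induction $0\in\Bad_{j+1}$. It remains to prove (i).

\emph{Step 1: averaging.} If $X\notin\Bad_{r+1}$, choose a cube $H_r(X)$ of $20^3$ points that contains $\Bad_r\cap N(X)$. Take $H_r(X)$ to be empty if this intersection is empty. We will use the following elementary fact. If $\Omega$ is a box with sides between $3b$ and $4b$, and $H$ is a cube of $20^3$ points, then any two points of $\Omega\setminus H$ are joined inside $\Omega\setminus H$ by a path of length at most $Cb$.

Given a finitely supported $f_0=f$ on $\Z^3\setminus\Bad_0$, define $f_{r+1}(X)$, for $X\notin\Bad_{r+1}$, as the mean of $f_r$ over $K(X)\setminus H_r(X)$. Let $\En_r(\Omega)$ be the sum of $(f_r(x)-f_r(y))^2$ over neighbours $x,y\in\Omega\setminus\Bad_r$, and write $\En_r=\En_r(\Z^3)$. By the fact above,
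\begin{equation}\label{eq:osc}
 (f_r(y)-f_r(y'))^2\leq Cb\,\En_r(N(X))\qquad\text{for }y,y'\in N(X)\setminus H_r(X).
\end{equation}

Let $X$ and $X'=X+\be_i$ be outside $\Bad_{r+1}$. Let $K'$ be the set of $y\in K(X)$ for which the segment from $y$ to $y+b\be_i$ avoids $H_r(X)\cup H_r(X')$. It contains all but at most $800b$ points of $K(X)$. By \eqref{eq:osc}, the mean of $f_r$ over $K'$ differs from $f_{r+1}(X)$ by at most $Cb^{-3/2}\En_r(N(X))^{1/2}$. The same holds for $K'+b\be_i$ and $X'$.

Each of the segments has $b$ steps, and each pair of neighbours lies on at most $b$ of them. So the squared difference of the means over $K'$ and $K'+b\be_i$ is at most $b^2\En_r(N(X))/|K'|\leq2\En_r(N(X))/b$. Summing over all pairs $X\sim X'$ gives $\En_{r+1}\leq(C/b)\En_r$. We fix $b$ so large that
\begin{equation}\label{eq:contract}
 \En_r\leq8^{-r}\En(f)\qquad\text{for all }r.
\end{equation}

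\emph{Step 2: branching.} Call $x$ an \emph{$r$-border point} if $x\notin\Bad_r$ and $x$ has a neighbour in $\Bad_r$. Let $X$ be an $(r+1)$-border point with a neighbour $X^*\in\Bad_{r+1}$, and put $\Omega_X=N(X)\cup N(X^*)$. Let $\mathcal K$ be the connected component of $\Omega_X\setminus\Bad_r$ that contains $N(X)\setminus H_r(X)$.

We claim that the points of $\Bad_r\cap\Omega_X$ with a neighbour in $\mathcal K$ form a set of diameter at least $20$. Otherwise they lie in a cube $H$ of $20^3$ points. The set $\Omega_X\setminus H$ is connected, meets $\mathcal K$ and contains none of these points, so it is contained in $\mathcal K$. But then $\Bad_r\cap N(X^*)\subseteq H$, which contradicts $X^*\in\Bad_{r+1}$.

Hence $\mathcal K$ contains two $r$-border points at distance at least $18$, which we call the \emph{children} of $X$. A child $x$ is joined inside $\mathcal K$ to every point of $K(X)\setminus H_r(X)$, so
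\begin{equation}\label{eq:link}
 (f_r(x)-f_{r+1}(X))^2\leq C_b\,\En_r(\Omega_X).
\end{equation}
Note that $\Omega_X\subseteq bX+[-2b,3b)^3$. If $X$ and $\tilde X$ are at distance at least $18$, then so are the boxes $\Omega_X$ and $\Omega_{\tilde X}$.

\emph{Step 3: the tree.} Let $n\geq0$ be the rank. For $r>n$ the set $\Bad_r$ avoids $N(0)$, and in particular $0\notin\Bad_r$. The component of $N(0)\setminus\Bad_n$ containing $N(0)\setminus H_n(0)$ is not all of $N(0)$. It therefore contains an $n$-border point $x_*$. As in \eqref{eq:link},
\[
 (f_n(x_*)-f_{n+1}(0))^2\leq C_b\En_n,\qquad (f_r(0)-f_{r+1}(0))^2\leq C_b\En_r\quad(r>n).
\]
Moreover $f_r(0)\to0$, since $f_r(0)$ is an average of values of $f$ with weights at most $(2/b^3)^r$.

Put $W_n=\{x_*\}$, and for $r<n$ let $W_r$ be the set of children of the points of $W_{r+1}$. By induction, $W_r$ consists of $2^{n-r}$ points at mutual distance at least $18$, and the boxes $\Omega_X$, $X\in W_{r+1}$, are disjoint. Let $a_r=(\sum_{x\in W_r}f_r(x)^2)^{1/2}$. Then \eqref{eq:link} and the triangle inequality give
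\[
 a_r\leq\sqrt2\,a_{r+1}+(2C_b\En_r)^{1/2}\quad(r<n),\qquad a_n\leq\sum_{r\geq n}(C_b\En_r)^{1/2}.
\]
With \eqref{eq:contract}, this yields
\[
 a_0\leq\sum_{r\geq0}2^{r/2}\big(2C_b8^{-r}\En(f)\big)^{1/2}=2\big(2C_b\En(f)\big)^{1/2}.
\]
The set $W_0$ does not depend on $f$, so it is exposed as soon as $C_0\geq8C_b$.

Finally, let $\cW_n$ be the family of all sets $W_0$ that arise in this way from some $\Bad$ of rank $n$. The tree has fewer than $2^{n+1}$ nodes. The root has at most $125b^3$ possible positions, and so has every other node once its parent is given. Thus $|\cW_n|\leq(125b^3)^{2^{n+1}}$, and we enlarge $C_0$ accordingly.
\end{proof}

\subsection*{The density of dark edges}

Apply Lemma~\ref{lem:tree} to the set of bad blocks. By Lemma~\ref{lem:exposed}, its rank equals $n\geq0$ with probability at most $(C_0\rho)^{2^n}$. This bound holds for every $\Lambda$, so by translation it holds around every block. Write $\mathcal C(x)$ for the $*$-connected component of $x$ in $\Bad$, which is empty if $x$ is good. Uniformly in $\Lambda$ and $x$, we obtain for small $p$
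\begin{equation}\label{eq:tails}
 \bP[x\text{ is bad}]=o(1),\qquad \bP[\diam\mathcal C(x)\geq41b^j]\leq2^{-2^j}\quad(j\geq0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Fix an edge $e$ and let $c=[0,m)^3$. There are $m^3/8$ translates of $e$ by $2\Z^3$ with head in $c$. Let $\Lambda$ be a cube made of cells and containing $c$. If $c$ is good, at most $3\eta m^2/2$ of its pieces are not lit, so at most $3\eta m^3/2$ dark edges have their head in $c$. By \eqref{eq:tails}, the expected proportion of dark edges among the translates of $e$ is at most $12\eta+o(1)$, uniformly in $\Lambda$.

An edge on a finite trajectory is dark once $\Lambda$ is large enough. Letting $\Lambda$ increase to the whole lattice, we obtain $1-\theta(p)\leq12\eta+o(1)$. Since $\eta$ was arbitrary, $\theta(p)\to1$. The existence of an infinite trajectory is invariant under $2\Z^3$, so it has probability one whenever $\theta(p)>0$.
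\end{proof}

\section{Conductance -- proofs}\label{sec:cond}

We take $\eta=1/8$ and fix $p$ so small that \eqref{eq:tails} applies. In this section constants may depend on $p$. We use the following fact \cite[Lemma~2.23]{Kes86}; see also \cite{Tim13}. Let $\mathcal C\subseteq\Z^3$ be finite and $*$-connected. Its \emph{outer boundary} is the set of points at distance one from $\mathcal C$ that are joined to infinity by a nearest-neighbour path avoiding $\mathcal C$. This set is connected by nearest-neighbour steps.

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
Since $\tau_p$ is non-increasing, we may assume that $L$ is a multiple of $M$. Let $\Lambda=[0,L)\times[0,\lambda)^2$, where $\lambda$ is a large multiple of $M$. Consider the diagram formed by the lit strings alone. Let $u(e)$ be the probability that its walk from $e$ stops at an exit on the right face.

\emph{An upper bound on the energy.} Let $g$ be the sum of $u$ over the entrances that are not on the right face. By Lemma~\ref{lem:exit}, $\bE[g]$ is the expected number of lit strings from these entrances to the right face. There are $\lambda^2/4$ entrances on the left face and at most $CL\lambda$ on the four sides. Hence
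\[
 \bE[g]\leq\tau_p(L)\lambda^2/4+CL\lambda.
\]

By Lemma~\ref{lem:exit} again, the sum of $u$ over all entrances is the number of exits on the right face. This equals the number of entrances on that face. So the sum of $1-u$ over the latter is $g$. Since $1-u^2\leq2(1-u)$, identity \eqref{eq:energy} gives $2p(1-p)D\leq2g$.

Take $\nu_c$ from Lemma~\ref{lem:cell}. For cells outside $\Lambda$, put $\nu_c=1$ if $c\subseteq\{x_1\geq L\}$ and $\nu_c=0$ otherwise. For a good block $x$, let $f(x)=\nu_c$, where $c$ is the cell containing $Mx$. Let $\Omega$ be the set of blocks at distance at most $2$ from a block of $\Lambda$, and let $\En_\Omega$ be the sum of $(f(x)-f(y))^2$ over good neighbours $x,y\in\Omega$.

Lemma~\ref{lem:cell}(ii) controls all pairs of adjacent good cells in $\Omega$, except for the $O(\lambda)$ pairs outside $\Lambda$ across which $\nu$ jumps from $0$ to $1$. Thus $\En_\Omega\leq C(D+\lambda)$, and
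\begin{equation}\label{eq:upper}
 \bE[\En_\Omega]\leq C\big(\tau_p(L)\lambda^2+L\lambda\big).
\end{equation}

\emph{A lower bound on the energy.} Consider one of the $(\lambda/M)^2$ rows of blocks parallel to $\be_1$ that pass through $\Lambda$, between the positions $-2$ and $L/M+1$. Bad blocks are at distance at most $1$ from a block of $\Lambda$. So both ends of the row are good, and $f$ takes the values $0$ and $1$ there.

Follow the row from left to right. Whenever the next block belongs to a $*$-connected component $\mathcal C$ of $\Bad$, move along the outer boundary of $\mathcal C$ to the block that follows the last block of $\mathcal C$ on the row. Both ends of this detour lie on the outer boundary, which consists of good blocks of $\Omega$. After erasing loops we obtain a path of good blocks along which $f$ changes by $1$.

For neighbours $x,y\in\Omega$, let $w(x,y)$ be the number of rows whose path steps between $x$ and $y$. Then $w(x,y)$ is at most $1$ plus the sum of $(\diam\mathcal C+1)^2$ over the components $\mathcal C$ at distance one from $x$. By \eqref{eq:tails}, $\bE[w(x,y)^2]\leq C$. Moreover,
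\[
 (\lambda/M)^2\leq\sum_{x\sim y}w(x,y)\,|f(x)-f(y)|,
\]
where the sum is over the at most $CL\lambda^2$ pairs of good neighbours in $\Omega$. Take expectations and apply the Cauchy--Schwarz inequality. Together with \eqref{eq:upper}, this gives
\[
 \lambda^4\leq CL\lambda^2\big(\tau_p(L)\lambda^2+L\lambda\big).
\]
Dividing by $\lambda^4$ and letting $\lambda\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
If the trajectory of the cut edge is infinite, it reaches the boundary of the box without returning to that edge. So (i) follows from \eqref{eq:qc} and Theorem~\ref{thm:inf}.

For (ii), note that a crossing of the slab is a finite string. The probability that the string from a left entrance ends on the right face therefore tends to $\tau_p(L)$ as the distance from that entrance to the four sides grows. There are $(1+o(1))\lambda^2/4$ left entrances as $\lambda\to\infty$. By \eqref{eq:qc}, the limit in (ii) equals $\tau_p(L)/2$, and Theorem~\ref{thm:slab} completes the proof.
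\end{proof}

\end{document}
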